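\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}
\newtheorem*{mainthm}{Theorem \ref{MainThm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\res}{\mathbin{\upharpoonright}}

\begin{document}
\title{Every elementary embedding collapses a successor cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If \(j:V\to M\) is a nontrivial elementary embedding, then there is a proper class of cardinals \(\gamma\) such that \(j(\gamma)\) and \(j(\gamma^+)\) have the same cardinality. This strengthens the Kunen inconsistency theorem. It also shows, with no hypothesis beyond the Axiom of Choice, that there are no nontrivial weakly cardinal preserving embeddings, a statement that Goldberg derived from the Ultrapower Axiom.
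\end{abstract}

\section{Introduction}
By Kunen's theorem \cite{Kunen}, the target of a nontrivial elementary embedding \(j:V\to M\) must differ from \(V\). The usual proofs locate a rather delicate difference: a set of ordinals missing from \(M\), or a stationary set or scale of \(M\) that is not one in \(V\). They leave open the possibility that \(j\) respects the coarsest invariant of a set, its cardinality. In this paper we rule out that possibility.

\begin{defn}
An elementary embedding \(j:V\to M\) is {\it cardinal preserving} if every cardinal of \(M\) is a cardinal. It is {\it weakly cardinal preserving} if \(j(\gamma)\) is a cardinal whenever \(\gamma\) is.
\end{defn}

Caicedo \cite{Caicedo} asked whether a nontrivial embedding can be cardinal preserving. The question for the weaker notion, also attributed to him, is \cite[Question 8.4.7]{UA}. Goldberg \cite{Note} showed that a cardinal preserving embedding would yield the consistency of a strongly compact cardinal, and Goldberg and Thei \cite{GT} refuted embeddings in the opposite direction, from a cardinal correct inner model into \(V\). For embeddings of \(V\) itself, there are the following conditional results \cite{UA,Comb}.

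\begin{thm}[Goldberg]
Under the Ultrapower Axiom, no nontrivial embedding is weakly cardinal preserving. If there is a proper class of strongly compact cardinals, no nontrivial embedding is cardinal preserving.\qed
\end{thm}

The second statement is an application of the theory of indecomposable ultrafilters. Suppose \(j\) is weakly cardinal preserving, has critical point \(\kappa\), and fixes a cardinal \(\delta>\kappa\). Then \(j\) is discontinuous at \(\delta^{+\kappa+1}\), but continuous at every regular cardinal between \(\delta\) and \(\delta^{+\kappa}\). Hence \(\delta^{+\kappa+1}\) carries a uniform ultrafilter that is indecomposable at all of these cardinals. Above a strongly compact cardinal, sufficiently indecomposable ultrafilters give rise to measurable cardinals \cite{Structure,Comb}, and this leads to a contradiction. That step is not available in ZFC, as the models of Sheard \cite{Sheard} and of Ben-David and Magidor \cite{BDM} show.

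Our main result needs neither hypothesis, and it refutes a still weaker property: no nontrivial embedding is one-to-one on cardinalities.

\begin{mainthm}
Suppose \(j:V\to M\) is a nontrivial elementary embedding and \(\delta\) is a cardinal above its critical point with \(j(\delta)=\delta\). Then there is a cardinal \(\gamma\geq\delta\), below the least beth fixed point greater than \(\delta\), such that \(|j(\gamma)|=|j(\gamma^+)|\).
\end{mainthm}

Every embedding fixes a proper class of cardinals, so we obtain:

\begin{cor}
A nontrivial elementary embedding \(j:V\to M\) sends a proper class of successor cardinals to ordinals that are not cardinals. In particular, it is not weakly cardinal preserving, and it does not send all regular cardinals to regular cardinals.\qed
\end{cor}

One cannot replace \(\gamma^+\) with \(\gamma^{++}\) in the theorem, or require \(\gamma\) to be regular, unless the axiom \(I_2\) is inconsistent with GCH (Proposition \ref{Sharp}).

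The hypothesis we refute does not mention the cardinals of \(M\) outside the range of \(j\), or even the images of singular cardinals. The proof therefore cannot appeal to any general resemblance between \(M\) and \(V\). It instead plays two features of \(j\) against each other. A long interval of discontinuities behaves like strong compactness, and produces scales with bad points of many cofinalities (Theorem \ref{Unbounded}). Indecomposability makes these bad points reflect, so that there can be no first place where they appear (Theorem \ref{Bounded}). In Section \ref{MainSection} we show that an embedding that is one-to-one on cardinalities meets the hypotheses of both theorems.

We work in von Neumann--Bernays--G\"odel set theory with the Axiom of Choice. The targets of all embeddings are transitive, and all notions are computed in \(V\) unless a model is indicated.

\section{Good points and scales}
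The material in this section is due to Shelah \cite{Shelah} or is a small variation on his arguments. See \cite{AM} for an exposition.

\begin{defn}
Let \(I\) be a nonempty set of ordinals with no largest element. ``For large \(\beta\)'' means for all \(\beta\) in some nonempty final segment of \(I\). For \(u,v:I\to\text{Ord}\), write \(u<v\) if \(u(\beta)<v(\beta)\) for all \(\beta\), and \(u<^*v\) if this holds for large \(\beta\).
\begin{itemize}
\item A {\it chain on \(I\)} is a \(<^*\)-increasing sequence \(\vec f=\langle f_\eta:\eta<\ell\rangle\) of limit length.
\item An {\it exact upper bound} of \(\vec f\) is a function \(h\) such that \(f_\eta<^*h\) for all \(\eta\), and every \(u<^*h\) satisfies \(u<^*f_\eta\) for some \(\eta\).
\item The chain is {\it good} if there is an unbounded \(A\subseteq\ell\) such that for large \(\beta\), the sequence \(\langle f_\eta(\beta):\eta\in A\rangle\) is strictly increasing.
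\item A limit ordinal \(\eta<\ell\) is a {\it good point} if \(\vec f\res\eta\) is good, and a {\it bad point} otherwise.
\item A {\it scale} in a product of regular cardinals is a chain that is \(<^*\)-cofinal in that product.
\end{itemize}
\end{defn}

Goodness is upward absolute, and it persists when the functions are restricted to an unbounded subset of \(I\). If \(A\) witnesses that \(\vec f\) is good, then every limit point of \(A\) below \(\ell\) is a good point.

\begin{lma}[Shelah]\label{Eub}
Suppose \(\vec f\) is a chain on \(I\) of length \(\ell\), where \(\cf(\ell)>|I|\).
\begin{enumerate}
\item[(1)] If \(\cf(\ell)>2^{|I|}\), then \(\vec f\) has an exact upper bound.
\item[(2)] An exact upper bound remains one when all functions are restricted to an unbounded subset of \(I\). It is eventually less than or equal to any other upper bound, so any two exact upper bounds eventually agree.
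\item[(3)] If \(h\) is an exact upper bound, then for large \(\beta\), \(h(\beta)\) is a limit ordinal of cofinality at most \(\cf(\ell)\). If \(\cf(h(\beta))\leq\epsilon\) for large \(\beta\), then \(\cf(\ell)\leq\epsilon^{|I|}\).
\item[(4)] \(\vec f\) is good if and only if it has an exact upper bound \(h\) such that \(\cf(h(\beta))\) is eventually equal to a constant greater than \(|I|\). This constant is then \(\cf(\ell)\).
\end{enumerate}
\end{lma}
\begin{proof}
Part (1) is \cite[Lemma 24.10]{Jech}, and (2) follows directly from the definition.

For (3), suppose that on an unbounded set, \(h(\beta)\) is a successor or has cofinality greater than \(\cf(\ell)\). On that set the chain is eventually bounded by a function strictly below \(h\), contrary to (2). If \(Z_\beta\) is cofinal in \(h(\beta)\), then \(\prod_\beta Z_\beta\) and \(\vec f\) are mutually cofinal, which gives the second assertion.

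For (4), if \(A\) witnesses goodness, take \(h(\beta)=\sup_{\eta\in A}f_\eta(\beta)\). Conversely, suppose \(\cf(h(\beta))=\epsilon>|I|\) for large \(\beta\). There is then a pointwise increasing sequence \(\langle e_\zeta:\zeta<\epsilon\rangle\) that is mutually cofinal with \(\vec f\), so \(\epsilon=\cf(\ell)\). Thinning it out, choose \(\eta_\zeta\) with \(e_\zeta<^*f_{\eta_\zeta}<^*e_{\zeta+1}\). For unboundedly many \(\zeta\) these inequalities hold on the same final segment of \(I\), and the corresponding \(\eta_\zeta\) witness goodness.
\end{proof}

By (4), if \(\cf(\ell)>|I|\), then a cofinal subchain of a good chain is good.

\begin{lma}\label{TwoBounds}
Suppose \(M\) is an inner model of \textnormal{ZFC} and \(\vec f\in M\) is a chain on \(I\) of length \(\ell\), where \(\cf(\ell)>2^{|I|}\). Then \(\vec f\) has an exact upper bound \(h\) in \(V\) and an exact upper bound \(g\) in the sense of \(M\), and for large \(\beta\),
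\[\cf(h(\beta))\leq\cf^M(g(\beta)).\]
If moreover \(\vec f\) is good and \(\cf^M(\ell)=\cf(\ell)\), then \(\vec f\) is good in \(M\).
\end{lma}
\begin{proof}
Lemma \ref{Eub}(1) applies in both models. In \(M\), choose for large \(\beta\) a cofinal set \(Z_\beta\subseteq g(\beta)\) of order type \(\cf^M(g(\beta))\). For \(\eta<\ell\) and large \(\beta\), let \(p_\eta(\beta)=\min(Z_\beta\setminus f_\eta(\beta))\). Since \(p_\eta\in M\) and \(p_\eta<^*g\), some member of the chain dominates \(p_\eta\). Hence \(p_\eta<^*h\).

Suppose that for unboundedly many \(\beta\), the set \(Z_\beta\cap h(\beta)\) has a bound \(u(\beta)<h(\beta)\). Set \(u(\beta)=0\) elsewhere, and fix \(\eta\) with \(u<^*f_\eta\). Then \(p_\eta(\beta)\geq h(\beta)\) for unboundedly many \(\beta\), a contradiction. So \(Z_\beta\cap h(\beta)\) is cofinal in \(h(\beta)\) for large \(\beta\), which proves the inequality.

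Under the additional hypotheses, Lemma \ref{Eub} gives
\[\cf(\ell)=\cf(h(\beta))\leq\cf^M(g(\beta))\leq\cf^M(\ell)=\cf(\ell)\]
for large \(\beta\). Now apply Lemma \ref{Eub}(4) in \(M\).
\end{proof}

We will use the following form of the Singular Cardinals Hypothesis.

\begin{defn}
A singular cardinal \(\gamma\) is {\it tame} if every unbounded set of regular cardinals below \(\gamma\) has an unbounded subset \(T\) such that there is a scale of length \(\gamma^+\) in \(\prod T\).
\end{defn}

Recall that if \(T\) is an unbounded set of regular cardinals below a singular cardinal \(\gamma\), then any \(\gamma\) elements of \(\prod T\) have a \(<^*\)-bound in \(\prod T\). In particular, \(\prod T\) contains a chain of length \(\gamma^+\).

\begin{lma}[Shelah]\label{NotTame}
Suppose \(\gamma\) is singular, \(2^{\cf(\gamma)}<\gamma\), and \(\gamma\) is not tame. Then there is an unbounded set \(T\subseteq\gamma\) of regular cardinals, of order type \(\cf(\gamma)\), and a chain of length \(\gamma^+\) in \(\prod T\) for which every point of cofinality greater than \(\cf(\gamma)\) is good.
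\end{lma}
\begin{proof}
Let \(T\), of order type \(\cf(\gamma)\), witness that \(\gamma\) is not tame. Any \(\gamma^+\) elements of \(\prod T\) have a \(<^*\)-bound in \(\prod T\). Otherwise there would be an unbounded chain of length \(\gamma^+\). It would have an exact upper bound \(h\), and it would restrict to a scale on the unbounded set \(\{\theta\in T:h(\theta)=\theta\}\).

For limit \(\eta<\gamma^+\), fix a cofinal set \(C_\eta\subseteq\eta\) of order type \(\cf(\eta)\). By recursion, choose \(f_\zeta\in\prod T\) to be a \(<^*\)-bound for all earlier functions and for all of the functions
\[\theta\mapsto\sup\{f_{\zeta'}(\theta):\zeta'\in C_\eta\cap\zeta\}\qquad(\eta<\gamma^+\text{ a limit ordinal}).\]
Suppose \(\cf(\eta)>\cf(\gamma)\). For unboundedly many \(\zeta\in C_\eta\), the function \(f_\zeta\) exceeds the displayed function on the same final segment of \(T\). These \(\zeta\) witness that \(\eta\) is good.
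\end{proof}

\begin{lma}\label{Scales}
Suppose \(\tau\) and \(\mu\) are infinite cardinals with \(2^\tau<\mu\), and let \(\theta_\beta=\mu^{+\beta+1}\). Assume \(\mu^{+\alpha}\) is tame for every \(\alpha\leq\tau\) of cofinality \(\omega\).
\begin{enumerate}
\item[(1)] For every limit \(\alpha\leq\tau\), there is a scale \(\vec f^\alpha\) of length \(\theta_\alpha\) in \(\prod_{\beta<\alpha}\theta_\beta\).
\item[(2)] For every \(\alpha\leq\tau\), the product \(\prod_{\beta\leq\alpha}\theta_\beta\) has a subset of size \(\theta_\alpha\) that is cofinal in the pointwise order.
\end{enumerate}
\end{lma}
\begin{proof}
We prove (1) by induction on \(\alpha\).

Suppose \(\cf(\alpha)=\omega\). Let \(\mathcal X\) be the family of unbounded \(X\subseteq\alpha\) for which \(\prod_{\beta\in X}\theta_\beta\) has a scale \(\vec s^X\) of length \(\theta_\alpha\). Since \(|\mathcal X|<\mu\), there is a chain \(\langle f_\eta:\eta<\theta_\alpha\rangle\) in \(\prod_{\beta<\alpha}\theta_\beta\) with \(s^X_\eta<^*f_\eta\res X\) for all \(X\in\mathcal X\) and all \(\eta\). Suppose some \(u\) in the product is dominated by no \(f_\eta\). Then each set \(\{\beta:f_\eta(\beta)\leq u(\beta)\}\) is unbounded, and a single set \(Y\) occurs in this way for unboundedly many \(\eta\). By tameness, \(Y\) contains some \(X\in\mathcal X\). But then \(u\res X\) bounds the scale \(\vec s^X\), which is impossible.

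Suppose \(\cf(\alpha)>\omega\). By a theorem of Shelah \cite[Theorem 24.16]{Jech}, there is a club \(C\subseteq\alpha\) of limit ordinals and a scale \(\langle s_\eta:\eta<\theta_\alpha\rangle\) in \(\prod_{\beta\in C}\theta_\beta\). Define \(F_\eta\in\prod_{\beta<\alpha}\theta_\beta\) by
\[F_\eta(\beta)=\sup\{f^{\alpha'}_{s_\eta(\alpha')}(\beta):\alpha'\in C,\ \alpha'>\beta\}.\]
Given \(u\) in the product, there is an \(\eta\) such that \(u\res\alpha'<^*f^{\alpha'}_{s_\eta(\alpha')}\) for large \(\alpha'\in C\). No such \(\alpha'\) is a limit point of \(\{\beta:F_\eta(\beta)\leq u(\beta)\}\), so this set is bounded. Thus the \(F_\eta\) are cofinal, and a chain of length \(\theta_\alpha\) dominating them is a scale.

Part (2) follows by induction. At a limit \(\alpha\), modify the members of \(\vec f^\alpha\) on initial segments using the cofinal families already obtained, and allow any value at \(\alpha\).
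\end{proof}

\section{Indecomposability and bad points}
Throughout this section, \(j:V\to M\) is an elementary embedding with critical point \(\kappa\), and \(\tau>\kappa\) is a regular cardinal with \(j(\tau)=\tau\).

An embedding \(i:V\to N\) is {\it continuous} at a limit ordinal \(\alpha\) if \(i(\alpha)=\sup i[\alpha]\). This depends only on \(\cf(\alpha)\). For regular \(\epsilon\), an ultrafilter is \(\epsilon\)-indecomposable exactly when its ultrapower embedding is continuous at \(\epsilon\). An embedding is continuous at every limit ordinal it fixes. If it fixes an infinite cardinal \(\gamma\), then it fixes \(\gamma^+\), since \(i(\gamma^+)=(\gamma^+)^N\leq\gamma^+\).

\begin{defn}
If \(\vec f\) is a chain of regular uncountable length \(\theta\), then \(B(\vec f)\) is the set of regular \(\epsilon<\theta\) such that the bad points of cofinality \(\epsilon\) are stationary in \(\theta\).
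\end{defn}

We begin with an upper bound on \(B(\vec f)\), which requires two lemmas.

\begin{lma}\label{Reflection}
Suppose \(i:V\to N\) is elementary, \(\epsilon<\theta\) are regular, and \(i\) is continuous at \(\epsilon\). If \(S\subseteq\theta\) is a stationary set of ordinals of cofinality \(\epsilon\), then \(i(S)\cap\sup i[\theta]\) is stationary in \(\sup i[\theta]\).
\end{lma}
\begin{proof}
On limit ordinals, the map \(\eta\mapsto\sup i[\eta]\) is increasing, continuous and cofinal in \(\sup i[\theta]\). It agrees with \(i\) on \(S\).
\end{proof}

The next lemma is a form of Zapletal's proof of Kunen's theorem \cite{Zapletal}. Closely related results on decomposability were proved by Lipparini \cite{Lipparini}.

\begin{lma}\label{Indecomposable}
Suppose \(U\) is a countably complete ultrafilter, \(\gamma\) is tame, and \(j_U(\gamma)=\gamma\). Then \(j_U\) is continuous at all sufficiently large regular cardinals below \(\gamma\).
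\end{lma}
\begin{proof}
Otherwise there is an unbounded set \(T\subseteq\gamma\) of regular cardinals at which \(j_U\) is discontinuous, together with a scale \(\langle s_\eta:\eta<\gamma^+\rangle\) in \(\prod T\). Let \(X\) be the underlying set of \(U\). For \(\epsilon\in T\), let \(F_\epsilon:X\to\epsilon\) represent \(\sup j_U[\epsilon]\).

For each \(x\in X\), the function \(\epsilon\mapsto F_\epsilon(x)\) is dominated by some \(s_\eta\). Since \(j_U\) is continuous at \(\gamma^+\), a single \(\eta\) works for \(U\)-almost all \(x\). For such \(x\), choose \(t(x)<\gamma\) so that \(F_\epsilon(x)<s_\eta(\epsilon)\) for all \(\epsilon\in T\) above \(t(x)\). Since \(j_U\) is continuous at \(\gamma\), some \(\epsilon\in T\) exceeds \(t(x)\) for \(U\)-almost all \(x\). Then \(\sup j_U[\epsilon]<j_U(s_\eta(\epsilon))\), which is absurd.
\end{proof}

The idea that bad points cannot reflect at the first cardinal where they occur goes back to Shelah's work on approachability \cite{Successors}. Here we apply it to many cofinalities at once.

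\begin{thm}\label{Bounded}
Suppose \(\gamma>2^\tau\) is tame and \(j(\gamma)=\gamma\). Suppose \(\theta>\gamma\) is regular and \(j\) is discontinuous at every regular cardinal in \((\gamma,\theta]\) that it moves. If \(\alpha<\tau\) has cofinality \(\kappa\) and \(\vec f\) is a chain on \(\alpha\) of length \(\theta\), then \(B(\vec f)\cap\gamma\) is bounded in \(\gamma\).
\end{thm}
\begin{proof}
Fix \(\gamma\) and \(\alpha\), and take a counterexample \(\vec f\) with \(\theta\) least. Let \(S_\epsilon\) be the set of its bad points of cofinality \(\epsilon\). We first observe:
\begin{quote}
\((*)\) If \(\eta<\theta\) has uncountable cofinality, then the set of \(\epsilon<\gamma\) such that \(S_\epsilon\cap\eta\) is stationary in \(\eta\) is bounded in \(\gamma\).
\end{quote}
Indeed, let \(\vec g\) be the subchain of \(\vec f\) indexed by a club in \(\eta\) of order type \(\cf(\eta)\). Good points of \(\vec g\) correspond to good points of \(\vec f\), so every such \(\epsilon\) belongs to \(B(\vec g)\). If there were unboundedly many, \(\vec g\) would be a shorter counterexample.

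{\it Case 1: \(j(\theta)>\theta\).} Then \(\sup j[\theta]<j(\theta)\). Let \(U\) be the ultrafilter on \(\theta\) derived from \(j\) using \(\sup j[\theta]\), and let \(i:V\to N\) be its ultrapower. Since \(j\) factors through \(i\), we have \(i(\gamma)=\gamma\). Since \(U\) contains the final segments of \(\theta\), the ordinal \(\ell=\sup i[\theta]\) is less than \(i(\theta)\).

By Lemmas \ref{Indecomposable} and \ref{Reflection}, \(i(S_\epsilon)\cap\ell\) is stationary in \(\ell\) for all sufficiently large \(\epsilon\in B(\vec f)\cap\gamma\). These sets are stationary in \(N\) as well, and the corresponding cardinals \(i(\epsilon)\) are unbounded in \(i(\gamma)\). By elementarity, this contradicts \((*)\).

{\it Case 2: \(j(\theta)=\theta\).} Then \(j(\vec f)\) is a chain on \(j(\alpha)<\tau\) of length \(\theta\). As \(\cf(\alpha)=\kappa\), the interval \([\sup j[\alpha],j(\alpha))\) is a nonempty final segment of \(j(\alpha)\). Whenever \(\eta<\eta'<\theta\), we have \(j(f_\eta)<j(f_{\eta'})\) everywhere on this interval. Hence \(j[\theta]\) witnesses that \(j(\vec f)\) is good.

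By Lemma \ref{TwoBounds}, \(j(\vec f)\) is good in \(M\), so \(\vec f\) is good. It therefore has a club of good points, and \(B(\vec f)\) is empty, a contradiction.
\end{proof}

We turn to a lower bound. The next lemma isolates Shelah's argument that strong compactness excludes good scales. It is used in this way in \cite{BM} and \cite{GT}.

\begin{lma}\label{Compactness}
Suppose \(\alpha\) is a limit ordinal fixed by \(j\), and \(\vec f\) is a chain on \(\alpha\) whose length has cofinality \(\theta\), where \(j\) is discontinuous at \(\theta\). Suppose \(\epsilon>\alpha\) is a cardinal with \(j(\epsilon)\leq\theta\), and every point of cofinality at least \(\epsilon\) is good. Then \(\vec f\) is good.
\end{lma}
\begin{proof}
Passing to the subchain indexed by a club, we may assume the length is \(\theta\). The ordinal \(\ell=\sup j[\theta]\) is less than \(j(\theta)\), and \(\cf^M(\ell)\geq\theta\geq j(\epsilon)\). Thus \(j(\vec f)\res\ell\) is good in \(M\), and hence in \(V\). So is its cofinal subchain \(\langle j(f_\eta):\eta<\theta\rangle\). Since \(j(f_\eta)(j(\beta))=j(f_\eta(\beta))\) and \(j[\alpha]\) is cofinal in \(\alpha\), a subset of \(\theta\) witnessing this also witnesses that \(\vec f\) is good.
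\end{proof}

This lemma yields bad points only for chains on ordinals fixed by \(j\), whereas Theorem \ref{Bounded} concerns ordinals of cofinality \(\kappa\). We bridge the gap by reflecting badness from \(\tau\) to a club of ordinals below \(\tau\). The argument is in the spirit of Silver's theorem \cite{Silver}; compare Levine's compactness theorem for weak square \cite{Levine}.

\begin{thm}\label{Unbounded}
Suppose \(\mu\) is a strong limit cardinal with \(\cf(\mu)>\tau\) and \(j[\mu]\subseteq\mu\). Suppose \(j\) is discontinuous at \(\mu^{+\beta+1}\) for all \(\beta\leq\tau\). Then for some \(\alpha<\tau\) of cofinality \(\kappa\), there is a chain \(\vec f\) on \(\alpha\) of length \(\mu^{+\alpha+1}\) such that \(B(\vec f)\cap\mu\) is unbounded in \(\mu\).
\end{thm}
\begin{proof}
Let \(\theta_\beta=\mu^{+\beta+1}\) and \(P=\prod_{\beta<\tau}\theta_\beta\).

If \(\alpha<\tau\) has cofinality \(\omega\), then \(\mu^{+\alpha}\) is tame. Otherwise, reindex the chain given by Lemma \ref{NotTame} as a chain on \(\omega\). It is good by Lemma \ref{Compactness} with \(\epsilon=\omega_1\), and this yields \(\theta_\alpha\) distinct ordinals below \(\mu^{+\alpha}\). We may therefore fix scales \(\vec f^\alpha\), for limit \(\alpha\leq\tau\), as in Lemma \ref{Scales}.

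For limit \(\alpha<\tau\), choose a club \(E_\alpha\subseteq\theta_\alpha\) that contains no bad point of \(\vec f^\alpha\) whose cofinality lies in \(\mu\setminus B(\vec f^\alpha)\). This is possible because \(\mu<\theta_\alpha\). For each \(u\in P\), choose \(u'\in P\) such that \(u<u'\) and, for all limit \(\alpha<\tau\),
\begin{equation}\label{Prime}
u'(\alpha)\in E_\alpha,\qquad f^\alpha_{u(\alpha)}<u'\res\alpha,\qquad u\res\alpha<^*f^\alpha_{u'(\alpha)}.
\end{equation}
Let \(E\subseteq\theta_\tau\) be the club of limit \(\eta\) such that for every \(\zeta<\eta\), the function \((f^\tau_\zeta)'\) is dominated by a member of \(\vec f^\tau\res\eta\). Fix a cardinal \(\gamma\) with \(\tau\leq\gamma<\mu\).

\begin{clm}\label{TopPoint}
There are \(\eta\in E\) and an exact upper bound \(g\in P\) of \(\vec f^\tau\res\eta\) such that \(\gamma<\cf(g(\beta))<\mu\) for all \(\beta\), and \(\cf(g(\beta))\) is not constant on any unbounded subset of \(\tau\).
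\end{clm}
\begin{proof}
Let \(\ell=\sup j[\theta_\tau]\). Then \(\ell<j(\theta_\tau)\), so \(\ell\in j(E)\). Consider the chain \(j(\vec f^\tau)\res\ell\), which belongs to \(M\). For \(\beta<\tau\), let
\[h(\beta)=\sup\{j(u)(\beta):u\in P\}.\]
Any \(\mu\) elements of \(P\) have a strict pointwise bound in \(P\). Thus \(\cf(h(\beta))>\mu\), and \(j(u)<h\) for all \(u\in P\). The ordinal \(j(u)(\beta)\) depends, monotonically, only on \(u\res(\beta+1)\). So \(\cf(h(\beta))\leq\theta_\beta\) by Lemma \ref{Scales}(2).

Suppose \(v<^*h\). For large \(\beta\), choose \(u_\beta\in P\) with \(v(\beta)<j(u_\beta)(\beta)\). Let \(u\) be a pointwise bound for the \(u_\beta\), and fix \(\zeta\) with \(u<^*f^\tau_\zeta\). Then \(v<^*j(f^\tau_\zeta)\). This shows that \(h\) is an exact upper bound of \(j(\vec f^\tau)\res\ell\) in \(V\).

Let \(g^*\) be an exact upper bound of the same chain in \(M\), and let \(c(\beta)=\cf^M(g^*(\beta))\). By Lemma \ref{TwoBounds}, \(c(\beta)>\mu>j(\gamma)\) for large \(\beta\). The function \(c\) is not constant on any unbounded set. If it were, the restriction of the chain to that level set of \(c\) would be good in \(M\), and hence in \(V\). We would then have \(\cf(h(\beta))=\cf(\ell)=\theta_\tau\) for unboundedly many \(\beta\), contrary to \(\cf(h(\beta))\leq\theta_\beta\).

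For large \(\beta\), we have \(c(\beta)\leq\cf^M(\ell)\). Also \(\cf^M(\ell)<(j(\mu)^{+\tau})^M\), since the latter is singular in \(M\) and \(\ell\) lies below its successor in \(M\). So there are fewer than \(\tau\) cardinals of \(M\) in the interval \([j(\mu),\cf^M(\ell)]\). Each is a value of \(c\) only boundedly often, and therefore \(c(\beta)<j(\mu)\) for large \(\beta\).

By elementarity, there are \(\eta\in E\) and an exact upper bound \(g\) of \(\vec f^\tau\res\eta\) with the required cofinalities for large \(\beta\). By Lemma \ref{Eub}(2), \(g(\beta)\leq f^\tau_\eta(\beta)<\theta_\beta\) for large \(\beta\). Redefine \(g\) to be \(\gamma^+\) on a suitable bounded set.
\end{proof}

\begin{clm}\label{LowerPoints}
For all sufficiently large limit \(\alpha<\tau\), \(g(\alpha)\in E_\alpha\) and \(g\res\alpha\) is an exact upper bound of \(\vec f^\alpha\res g(\alpha)\).
\end{clm}
\begin{proof}
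For each limit \(\alpha\) at which this fails, choose a witness of one of the following kinds:
\begin{enumerate}
\item[(a)] an ordinal \(\zeta_\alpha<g(\alpha)\) such that \(E_\alpha\cap(\zeta_\alpha,g(\alpha))=\emptyset\);
\item[(b)] an ordinal \(\zeta_\alpha<g(\alpha)\) such that \(f^\alpha_{\zeta_\alpha}\not<^*g\res\alpha\);
\item[(c)] a function \(v_\alpha<g\res\alpha\) dominated by no member of \(\vec f^\alpha\res g(\alpha)\).
\end{enumerate}
Every \(g(\beta)\) has cofinality greater than \(\tau\). So there is a \(v<g\) with \(\zeta_\alpha\leq v(\alpha)\) and \(v_\alpha\leq v\res\alpha\) whenever these are defined. Fix \(\zeta<\eta\) such that \(u=f^\tau_\zeta\) dominates \(v\). Since \(\eta\in E\), we have \(u'<^*g\). Thus there is a \(\beta_0<\tau\) such that
\[v(\beta)<u(\beta)<u'(\beta)<g(\beta)\qquad(\beta_0\leq\beta<\tau).\]
For limit \(\alpha>\beta_0\), the three clauses of (\ref{Prime}) contradict (a), (b) and (c), respectively.
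\end{proof}

Each value of \(\beta\mapsto\cf(g(\beta))\) is attained only boundedly often. Hence for a club of \(\alpha<\tau\), this function is not eventually constant below \(\alpha\). By Claim \ref{LowerPoints} and Lemma \ref{Eub}, for all sufficiently large \(\alpha\) in this club, \(g(\alpha)\) is a bad point of \(\vec f^\alpha\) lying in \(E_\alpha\). The choice of \(E_\alpha\) then gives
\[\cf(g(\alpha))\in B(\vec f^\alpha)\cap(\gamma,\mu).\]
In particular, this holds for some \(\alpha\) of cofinality \(\kappa\). Since \(\cf(\mu)>\tau\), a single such \(\alpha\) works for unboundedly many \(\gamma<\mu\).
\end{proof}

\section{Collapsing a successor cardinal}\label{MainSection}
To combine Theorems \ref{Bounded} and \ref{Unbounded}, we need a long interval of cardinals moved by \(j\), and many tame fixed points below it. Both will come from the regularity of \(j(\mu^+)\) for a single well-chosen singular cardinal \(\mu\). The link between cardinal preservation and discontinuity used in Claim \ref{Discontinuous} was observed by Caicedo \cite{Caicedo}, and the cardinal \(\delta^{+\kappa+1}\) is the one used by Goldberg \cite{UA,Comb}.

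\begin{thm}\label{MainThm}
Suppose \(j:V\to M\) is a nontrivial elementary embedding and \(\delta\) is a cardinal above its critical point with \(j(\delta)=\delta\). Then there is a cardinal \(\gamma\geq\delta\), below the least beth fixed point greater than \(\delta\), such that \(|j(\gamma)|=|j(\gamma^+)|\).
\end{thm}
\begin{proof}
\setcounter{clm}{0}
Let \(\kappa\) be the critical point of \(j\), and let \(\Omega\) be the least beth fixed point above \(\delta\). Assume towards a contradiction that \(|j(\gamma)|<|j(\gamma^+)|\) for all cardinals \(\gamma\in[\delta,\Omega)\). For each such \(\gamma\) we have \(j(\gamma^+)=(j(\gamma)^+)^M\leq|j(\gamma)|^+\), so \(j(\gamma^+)=|j(\gamma)|^+\) is a regular cardinal.

\begin{clm}\label{Discontinuous}
The embedding \(j\) is discontinuous at every regular \(\theta\in(\delta,\Omega)\) that it moves.
\end{clm}
\begin{proof}
If \(\theta\) is a successor cardinal, then \(j(\theta)\) is a regular cardinal above \(\theta\), so \(j[\theta]\) is bounded in it.

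Suppose \(\theta\) is a limit cardinal and \(j\) is continuous at \(\theta\). Then \(j(\theta)\) is a limit of cardinals, so \(j(\theta)\geq\theta^+\). Thus \(j\) moves \(\theta^+\), and is discontinuous there. We now repeat an argument of Kunen and Prikry \cite{KP}. Let \(S\) be the set of ordinals below \(\theta^+\) of cofinality \(\theta\). By Lemma \ref{Reflection}, \(j(S)\) reflects at \(\sup j[\theta^+]<j(\theta^+)\). By elementarity, \(S\) reflects at some ordinal below \(\theta^+\), which is impossible.
\end{proof}

We next fix some parameters:
\[\tau=\delta^+,\qquad\rho=\delta^{+\kappa+1},\qquad\rho_1=j(\rho),\qquad\chi=\delta^{+\tau+1}.\]
If \(\beta\) is fixed by \(j\), then so is \(\delta^{+\beta}\), since \(j(\delta^{+\beta})=(\delta^{+\beta})^M\leq\delta^{+\beta}\). Hence \(j\) fixes \(\tau\), \(\chi\) and every regular cardinal in \((\delta,\rho)\).

On the other hand, \(j\) moves \(\rho\). To see this, let \(\sigma=\delta^{+\kappa}\). Then \(j[\sigma]\subseteq\sigma\), and \(j(\sigma)>\sigma\) because \(\cf(\sigma)=\kappa\). Any wellorder \(R\) of \(\sigma\) embeds into \(j(R)\cap(\sigma\times\sigma)\in M\), so \((\sigma^+)^M=\rho\). Since \(j(\sigma)\) is a cardinal of \(M\), it follows that \(j(\rho)>j(\sigma)\geq\rho\). Thus \(\rho_1\) is regular, \(j\) is discontinuous at \(\rho\), and
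\[\tau<\rho<\rho_1\leq j(\rho_1)<\chi.\]

By induction, \(\beth_\beta^M<\beth_\beta^+\) for all \(\beta\). So \(j\) fixes \(\beth_\chi\), which has cofinality \(\chi\) and satisfies \(\chi<\beth_\chi<\Omega\). The strong limit cardinals in \((\chi,\beth_\chi)\) that are closed under \(j\) form a club. Let \(\langle\mu_\xi:\xi\leq\rho\rangle\) enumerate its first \(\rho+1\) elements, and set
\[\mu=\mu_\rho,\qquad\Lambda=j(\mu^+),\qquad\langle\nu_\xi:\xi<\rho_1\rangle=j(\langle\mu_\xi:\xi<\rho\rangle).\]
Since \(\cf(\mu)=\rho\), we have \(\mu<j(\mu)<\Lambda<\Omega\). The cardinal \(\Lambda\) is regular. Every ordinal in \([\mu,j(\mu))\) is moved, so by Claim \ref{Discontinuous}, \(j\) is discontinuous at every regular cardinal in this interval. The map \(X\mapsto j(X)\cap\mu\) injects \(P(\mu)\) into \(P(\mu)\cap M\), and \(j(\mu)\) is a strong limit cardinal in \(M\). Therefore \(2^\mu<j(\mu)\).

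Let \(\langle e_\eta:\eta<\Lambda\rangle\) be the image under \(j\) of a chain of length \(\mu^+\) in \(\prod_{\xi<\rho}\mu_\xi^+\). It is a chain on \(\rho_1\), and \(e_\eta(\xi)<(\nu_\xi^+)^M\) for all \(\eta\) and \(\xi\). As \(2^{\rho_1}<\mu\), it has an exact upper bound \(h\) in \(V\).

\begin{clm}\label{LongInterval}
For large \(\xi<\rho_1\), we have \(h(\xi)\leq(\nu_\xi^+)^M\) and \(\mu<\cf(h(\xi))<j(\mu)\). Moreover, \(\mu^{+\tau+1}<j(\mu)\).
\end{clm}
\begin{proof}
By Lemma \ref{Eub}(2), \(h(\xi)\leq(\nu_\xi^+)^M<j(\mu)\) for large \(\xi\). If \(\cf(h(\xi))\leq\mu\) on an unbounded set, then Lemma \ref{Eub}(3), applied to the restricted chain, gives \(\Lambda\leq\mu^{\rho_1}\leq2^\mu\). This is false.

If \(\cf(h(\xi))\) were constant on an unbounded set, its value would be \(\Lambda\) by Lemma \ref{Eub}(4). This is also false. Hence there are at least \(\rho_1\) regular cardinals between \(\mu\) and \(j(\mu)\), and \(\rho_1>\tau\).
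\end{proof}

\begin{clm}\label{ManyTame}
For stationarily many \(\xi<\rho\), \(\cf(\xi)\geq\tau\) and \(\mu_\xi\) is tame.
\end{clm}
\begin{proof}
Suppose not, and let \(C\subseteq\rho\) be a club of limit ordinals disjoint from the set in question. Let \(S^*=\{\xi\in j(C):\cf^M(\xi)\geq\tau\}\). By Lemma \ref{NotTame} and elementarity, \(M\) contains a sequence \(\langle(T_\xi,\vec f^\xi):\xi\in S^*\rangle\) with the following properties in \(M\). The set \(T_\xi\) is unbounded in \(\nu_\xi\) and consists of regular cardinals. The sequence \(\vec f^\xi\) is a chain in \(\prod T_\xi\) of length \(\nu_\xi^+\), and all of its points of cofinality at least \(\rho_1\) are good. This last property holds in \(V\) as well.

Now work in \(V\). Let \(S\) be the set of \(\xi\in j(C)\) of cofinality \(\tau\) that are large enough for Claim \ref{LongInterval} to apply. Then \(S\) is stationary in \(\rho_1\), and \(S\subseteq S^*\). For \(\xi\in S\), choose a cofinal set \(I_\xi\subseteq T_\xi\) of order type \(\tau\), and consider the chain
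\[\langle f^\xi_\zeta\res I_\xi:\zeta<h(\xi)\rangle.\]
The cofinality of its length lies in \((\mu,j(\mu))\), so \(j\) is discontinuous there. Reindex it as a chain on \(\tau\) and apply Lemma \ref{Compactness} with \(\epsilon=\rho_1\). We conclude that it is good. After discarding an initial segment of \(I_\xi\), we obtain an unbounded \(A_\xi\subseteq h(\xi)\) such that
\begin{equation}\label{Increasing}
\langle f^\xi_\zeta(\theta):\zeta\in A_\xi\rangle\text{ is strictly increasing for every }\theta\in I_\xi.
\end{equation}

The product \(\prod_{\xi\in S}A_\xi\) and the chain \(\langle e_\eta\res S:\eta<\Lambda\rangle\) are mutually cofinal under \(<^*\), and \(\Lambda\) is regular. So by recursion on \(\iota<\Lambda\) we can choose \(\eta_\iota<\Lambda\) and \(a_\iota,b_\iota\in\prod_{\xi\in S}A_\xi\) such that
\[a_\iota<^*e_{\eta_\iota}\res S<^*b_\iota<^*a_{\iota'}\qquad(\iota<\iota'<\Lambda).\]
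For each \(\iota\), choose \(t_\iota\in\prod_{\xi\in S}I_\xi\) such that for large \(\xi\in S\),
\begin{equation}\label{Sandwich}
f^\xi_{a_\iota(\xi)}(t_\iota(\xi))<f^\xi_{e_{\eta_\iota}(\xi)}(t_\iota(\xi))<f^\xi_{b_\iota(\xi)}(t_\iota(\xi)).
\end{equation}
There are at most \(\tau^{\rho_1}<\Lambda\) possibilities for \(t_\iota\). Hence there are a function \(t\) and a set \(J\subseteq\Lambda\) of size \(\Lambda\) such that \(t_\iota=t\) for all \(\iota\in J\). Since \(t(\xi)<\nu_\xi\), Fodor's lemma gives \(\xi_0<\rho_1\) and an unbounded \(S'\subseteq S\) such that \(t(\xi)<\nu_{\xi_0}\) for all \(\xi\in S'\).

For \(\eta<\Lambda\), define
\[F_\eta(\xi,\theta)=f^\xi_{e_\eta(\xi)}(\theta)\qquad(\xi\in S^*,\ \theta\in T_\xi\cap\nu_{\xi_0}).\]
Each \(F_\eta\) belongs to \(M\) and is a set of triples of ordinals below \(\nu_{\xi_0}\). Since \(j(\mu)\) is a strong limit cardinal in \(M\), there are at most \(|j(\mu)|<\Lambda\) such sets in \(M\). But if \(\iota<\iota'\) belong to \(J\), then (\ref{Increasing}) and (\ref{Sandwich}) show that for large \(\xi\in S'\),
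\[F_{\eta_\iota}(\xi,t(\xi))<f^\xi_{b_\iota(\xi)}(t(\xi))<f^\xi_{a_{\iota'}(\xi)}(t(\xi))<F_{\eta_{\iota'}}(\xi,t(\xi)).\]
So there are \(\Lambda\) distinct functions \(F_\eta\), a contradiction.
\end{proof}

By Claims \ref{Discontinuous} and \ref{LongInterval}, \(j\) is discontinuous at \(\mu^{+\beta+1}\) for all \(\beta\leq\tau\). Theorem \ref{Unbounded} therefore provides an \(\alpha<\tau\) of cofinality \(\kappa\) and a chain \(\vec f\) on \(\alpha\), of length \(\mu^{+\alpha+1}<\Omega\), such that \(B(\vec f)\cap\mu\) is unbounded in \(\mu\). For a club of \(\xi<\rho\), the set \(B(\vec f)\cap\mu_\xi\) is then unbounded in \(\mu_\xi\).

By Claim \ref{ManyTame}, we can choose \(\xi\) in this club such that \(\cf(\xi)\geq\tau\) and \(\mu_\xi\) is tame. The cardinal \(\mu_\xi\) is closed under \(j\), and its cofinality lies in \((\delta,\rho)\) and so is fixed by \(j\). Hence \(j(\mu_\xi)=\mu_\xi\). Also \(\mu_\xi>2^\tau\). In view of Claim \ref{Discontinuous}, Theorem \ref{Bounded} applies with \(\gamma=\mu_\xi\) and shows that \(B(\vec f)\cap\mu_\xi\) is bounded in \(\mu_\xi\). This contradiction completes the proof.
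\end{proof}

Successors of singular cardinals play an essential role in the theorem. Recall that \(I_2\) asserts the existence of an elementary \(j:V\to M\) with \(V_\lambda\subseteq M\), where \(\lambda\) is the least fixed point of \(j\) above its critical point.

\begin{prp}\label{Sharp}
Assume \textnormal{GCH} and \(I_2\). Then there is a nontrivial elementary embedding \(j:V\to M\) such that \(|j(\gamma)|<|j(\gamma^+)|\) for every regular \(\gamma\). Consequently \(|j(\gamma)|<|j(\gamma^{++})|\) for every infinite cardinal \(\gamma\).
\end{prp}
\begin{proof}
Let \(j\) be the ultrapower by the extender of length \(\lambda\) derived from a witness to \(I_2\). Then \(j(\lambda)=\lambda\) and \(V_\lambda\subseteq M\), so \(j\) sends cardinals below \(\lambda\) to cardinals. If \(\gamma>\lambda\) is regular, then \(|j(\gamma)|\leq\gamma^\lambda=\gamma<|j(\gamma^+)|\).
\end{proof}

Two natural strengthenings of Theorem \ref{MainThm} are not settled here. The first asks whether the conclusion of Claim \ref{Discontinuous} in its proof is already contradictory.

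\begin{qst}
Must every nontrivial elementary embedding \(j:V\to M\) be continuous at some regular cardinal that it moves?
\end{qst}

The second is the general form of Caicedo's question \cite[Question 1.4]{GT}. Our argument does not apply to it, because Theorem \ref{Bounded} uses the fact that the stationary sets of the domain of \(j\) are stationary in \(V\).

\begin{qst}
Can there be a nontrivial elementary embedding between two inner models that both have the same cardinals as \(V\)?
\end{qst}

\end{document}
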